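\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=2.9cm]{geometry}

\newtheorem*{thm}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\CC}{\mathfrak{C}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Aut}{\mathrm{Aut}}
\DeclareMathOperator*{\E}{\mathbb{E}}

\begin{document}

\title{Power cancellation in sums of Sali\'e sums twisted by Hecke eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}

Let $D$ be an integer which is not a square, and let $\lambda_f(n)$ be the Hecke eigenvalues of a holomorphic or Maass cusp form for $\SL(2,\Z)$. For every fixed integer $h$ we show that
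\begin{align*}
\sum_{c\leq X}\lambda_f(c)\sum_{\nu^2\equiv D \bmod c}e\Big(\frac{h\nu}{c}\Big)\ll X^{1-\frac{1}{1000}}.
\end{align*}
Hence normalised Sali\'e sums, as the modulus varies, are orthogonal to Hecke eigenvalues with a power saving.

\section{Introduction}

A quadratic congruence $\nu^2\equiv D \bmod c$, with $D$ not a square, has a bounded number of roots on average over the modulus. The distribution of the fractions $\nu/c$ modulo one is governed by the Weyl sums
\begin{align*}
\rho_h(c)=\sum_{\substack{\nu \bmod c\\ \nu^2\equiv D \bmod c}}e\Big(\frac{h\nu}{c}\Big).
\end{align*}
A single $\rho_h(c)$ has too few terms to cancel, so all cancellation has to come from a sum over $c$. The trivial bound for a sum over $c\leq X$ is $O(X)$. The basic problem is to beat this bound when the modulus carries an arithmetic weight.

Without a weight, Hooley \cite{H63} obtained $O(X^{3/4+\epsilon})$ for $h\neq0$. Spectral methods were brought in by Bykovskii \cite{Byk} and Hejhal \cite{Hej}, and they lead to the exponent $2/3$. Moduli divisible by a given integer were treated by Iwaniec \cite{Iw}. Cancellation over prime moduli is due to Duke-Friedlander-Iwaniec \cite{DFI95} for $D<0$ and to T\'oth \cite{Toth} for $D>0$. For uniformity in $D$, see \cite{DFI12} and \cite{GM}.

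We now turn to weights which are Hecke eigenvalues. The Weyl sums are essentially the Sali\'e sums
\begin{align*}
T(m,n;c)=\sideset{}{^\star}\sum_{x \bmod c}\Big(\frac{x}{c}\Big)e\Big(\frac{mx+n\bar x}{c}\Big),
\end{align*}
the half-integral weight counterparts of the Kloosterman sums $S(m,n;c)$. Katz \cite{Katz} asked whether the numbers $S(1,1;p)/\sqrt p$ could be, up to sign, the Hecke eigenvalues of a Maass form. A partial answer was given by Xi \cite{Xi}.

\begin{thm}[P. Xi]
For every primitive Hecke-Maass cusp form $f$ of trivial nebentypus, there are infinitely many squarefree $c$ with at most $100$ prime factors such that $\lambda_f(c)\neq S(1,1;c)/\sqrt c$.
\end{thm}

One expects much more, namely that exponential sums of either kind to the modulus $c$ have no correlation with $\lambda_f(c)$, and that this holds with a power saving. To our knowledge no such estimate was known for either kind. Taking absolute values, in the manner of \cite{H64} and \cite{KS} for the roots or of \cite{Woo} for the eigenvalues, gains only a small power of $\log X$. An argument which uses nothing about $\lambda_f$ beyond its size and multiplicativity cannot pass $X/\log X$, because the values at large primes are then unconstrained. We settle the problem for the Weyl sums, and hence for the Sali\'e sums.

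\begin{theorem}\label{Main}
Let $D$ be an integer which is not a square. Let $f$ be a primitive holomorphic or Maass cusp form of any level, not equal to its twist by the quadratic character of $\Q(\sqrt D)$. Let $\varpi$ be a periodic function on $\Z$. Then, for $X\geq1$, any interval $I\subset[X,2X]$ and any integer $h$ with $|h|\leq X$, we have
\begin{align*}
\sum_{c\in I}\varpi(c)\lambda_f(c)\rho_h(c)\ll_{f,D,\varpi}X^{1-\frac{1}{1000}}.
\end{align*}
\end{theorem}

\begin{remark}
$\mathrm{(1)}$ The condition on $f$ holds for every form of level one. By dyadic subdivision the same bound holds for the sum over $c\leq X$, uniformly for $|h|\leq X^{999/1000}$.\\
\noindent
$\mathrm{(2)}$ For smoothed sums we obtain square root cancellation in mean square over any $X^{1-1/500}$ consecutive values of $h$ in $[-X,X]$; see Proposition \ref{meansq}. The large sieve for quadratic roots \cite{FI} requires $X$ values of $h$, and gives only the trivial bound for a single one.\\
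\noindent
$\mathrm{(3)}$ The exponent has not been optimised. Our argument does not reach sums over prime moduli, and it does not apply to Kloosterman sums.
\end{remark}

Sali\'e's evaluation of $T(m,n;c)$ turns Theorem \ref{Main} into the next statement.

\begin{theorem}\label{Salie}
Let $m$ and $n$ be integers such that $D=mn$ is not a square, and let $f$ be as in Theorem \ref{Main}. Then
\begin{align*}
\sum_{\substack{c\leq X\\ (c,2n)=1}}\lambda_f(c)\frac{T(m,n;c)}{\sqrt c}\ll_{f,m,n}X^{1-\frac{1}{1000}}.
\end{align*}
\end{theorem}

A few words on the method. We order the roots by their position on the circle, rather than by their moduli, and apply an inequality of van der Corput-Gallagher type \cite{Gal}. This removes $e(h\nu/c)$. Neighbouring roots are linked by small matrices $\gamma\in\SL(2,\Z)$, a fact which also underlies the fine-scale statistics of Marklof-Welsh \cite{MW}. We are thus led to the correlation of $\lambda_f(Q(z))$ with $\lambda_f(Q(z\gamma))$, where $Q$ is a binary quadratic form. Divisor sums over values of binary quartic forms, which are of the same level of difficulty, were evaluated by Daniel \cite{Dan} with a logarithmic saving. We need a power saving.

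To get it we separate the two factors by a two-dimensional form of Jutila's circle method \cite{Jut}, using factorable moduli as Munshi did in \cite{Mun}. We then apply the Voronoi formula over $\Q(\sqrt D)$ to each factor. The resulting character sum has a homogeneous phase. It is therefore exactly multiplicative in the modulus, and it reduces to counting the roots of a binary cubic form (see Section \ref{secchar}). This allows us to take the whole saving from one small factor of the modulus. Following Blomer-Harcos \cite{BH}, we encode the weight functions in the Kirillov model, so that no Bessel function appears.

\medskip
\paragraph*{\bf Notation} We write $e(x)=e^{2\pi ix}$ and $K=\Q(\sqrt D)$. The ring of integers, norm and non-trivial automorphism of $K$ are $\OO$, $\Nm$ and $\sigma$. On $K_\infty=K\otimes\R$ we fix a Euclidean norm $|\cdot|$ and the pairing $\langle z,\xi\rangle=\mathrm{Tr}(z\xi)$, with respect to which dual lattices and adjoints are taken. The symbol $\E$ denotes the average over a finite set. Implied constants may depend on $f$, $D$, $\varpi$ and the small positive number $\epsilon$, whose value may change from line to line. We assume that $X$ is large, and we call a quantity negligible if it is $O_j(X^{-j})$ for every $j$. The parameters are
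\begin{align}\label{param}
Y=X^{\frac12},\quad H=Y^{\frac1{250}},\quad R=Y^{\frac1{240}},\quad P=Y^{\frac{37}{72}},\quad L=Y^{\frac16},\quad C=PL=Y^{\frac{49}{72}}.
\end{align}
Finally,
\begin{align*}
n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad \bar n(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\qquad d(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix}\quad(y>0).
\end{align*}

\section{Preliminaries}

Here we put four standard tools into the shape in which they will be used.

\subsection{Roots and binary quadratic forms}

Let $\mathcal G$ be a symmetric integral $2\times2$ matrix of determinant $-D$. For row vectors $z,z'$ put $B(z,z')=z\mathcal G\,{}^tz'$ and $Q(z)=B(z,z)$. Let $\Aut(Q)$ be the group of $\gamma\in\SL(2,\Z)$ with $Q(z\gamma)=Q(z)$ for all $z$. It acts freely and properly on the conic $Q=1$, with compact quotient. Hence there is a smooth function $\Theta\geq0$ on $\{Q>0\}$, homogeneous of degree zero and compactly supported on this conic, such that
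\begin{align*}
\sum_{\gamma\in\Aut(Q)}\Theta(z\gamma)=1.
\end{align*}
We set $\Theta=0$ where $Q\leq0$. If $z\in\Z^2$ is primitive, we choose a matrix in $\SL(2,\Z)$ with bottom row $z$, call its top row $z'$, and put
\begin{align*}
x(z)=B(z,z')/Q(z)\bmod 1.
\end{align*}

\begin{lemma}\label{roots}
Let $Q$ run over the finitely many $\SL(2,\Z)$-classes of such forms. For any finitely supported function $g$ on the positive integers,
\begin{align*}
\sum_{c}g(c)\rho_h(c)=\sum_Q\ \sum_{z\ \mathrm{primitive}}\Theta(z)g(Q(z))e(hx(z)).
\end{align*}
\end{lemma}

\begin{proof}
This is the correspondence of Gauss. If $c\geq1$ and $\nu^2\equiv D \bmod c$, then
\begin{align*}
\begin{pmatrix}(\nu^2-D)/c&\nu\\ \nu&c\end{pmatrix}=\gamma_0\,\mathcal G\,{}^t\gamma_0
\end{align*}
for exactly one class representative $\mathcal G$, and for some $\gamma_0\in\SL(2,\Z)$ which is unique up to right multiplication by $\Aut(Q)$. The bottom row $z$ of $\gamma_0$ satisfies $Q(z)=c$ and $x(z)=\nu/c$. Replacing $\gamma_0$ by $n(1)\gamma_0$ replaces $\nu$ by $\nu+c$. So the pairs $(c,\nu\bmod c)$ correspond to the $\Aut(Q)$-orbits of primitive $z$ with $Q(z)>0$, and $\Theta$ has total mass one on each orbit.
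\end{proof}

From now on $Q$ is fixed. By completing the square we identify $\Q^2$ with $K$, and $\R^2$ with $K_\infty$, in such a way that $Q=\kappa\Nm$ with $\kappa\in\Q^\times$. Then $\Z^2$ becomes a lattice $\Lambda\subset K$. We continue to write $z\gamma$ for the action of $\gamma\in\SL(2,\Z)$.

\subsection{Cusp forms over $K$}

It suffices to prove Theorem \ref{Main} when $\varpi$ is the indicator function of a residue class $c_0\bmod q_0$, and we assume this. Let
\begin{align*}
\Omega=\mathrm{supp}\,\Theta\cap\{1/2\leq Q\leq3\},
\end{align*}
which is a compact subset of $K_\infty^\times$.

\begin{lemma}\label{phi}
There exist a function $A$ on $\Lambda$, a function $W\in C_c^\infty(K_\infty^\times)$ equal to $1$ on $\Omega$, an integer $N_0\geq1$ and a smooth function $\phi$ on $\SL(2,K_\infty)$ with the following properties.
\begin{enumerate}
\item If $z$ is primitive and $Q(z)>0$, then $A(z)=\varpi(Q(z))\lambda_f(Q(z))$.
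\item For all $Y>0$ and $\xi\in K_\infty$,
\begin{align*}
\phi\big(n(\xi)d(1/Y)\big)=\frac1Y\sum_{z\in\Lambda}A(z)W(z/Y)e(\langle z,\xi\rangle).
\end{align*}
\item The function $\phi$ is left invariant under the principal congruence subgroup $\Gamma(N_0)$ of $\SL(2,\OO)$. It is bounded, and so are all its right derivatives. Moreover
\begin{align*}
\int_{K_\infty/N_0\OO}\phi(\bar n(r)g)\,\mathrm dr=0\quad\text{for all }g.
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pi$ be the automorphic representation with $L(s,\pi)=L(s,f)$, and let $\Pi$ be its base change to $K$. Our hypothesis on $f$ means that $\Pi$ is cuspidal \cite{Lan}. Its central character has finite order. We take for $\phi$ the restriction to $\SL(2,K_\infty)$ of a factorisable smooth vector of $\Pi$, which we specify in the local Kirillov models attached to the standard additive character. Each of these models contains all smooth compactly supported functions; see \cite[\S2]{JL} and \cite[Proposition 3.8]{JS}.

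At infinity we take $|\Nm z|^{1/2}W(z)$, where $W$ is a product over the archimedean places. At the places above $p$ we take a function $|\Nm z|_p^{1/2}A_p(z)$ on $K_p^\times$, where $K_p=K\otimes\Q_p$, as follows.

Call $p$ good if it does not divide $2Dq_0$ or the level of $f$, and if $|\kappa|_p=1$ and $\Lambda_p=\OO_p$. For good $p$ we take the normalised spherical vector. Then $A_p$ is supported on $\Lambda_p$, and
\begin{align}\label{Ap}
A_p(z)=\lambda_f\big(p^{v_p(Q(z))}\big)
\end{align}
for $z\in\Lambda_p\setminus p\Lambda_p$. Indeed, if $p$ is inert, such a $z$ is a unit. If $p$ splits, both local components of $\Pi$ are $\pi_p$, and one of the two coordinates of $z$ is a unit.

For the finitely many remaining $p$, we define $A_p$ by \eqref{Ap} on the compact open set
\begin{align*}
E=\{z\in\Lambda_p\setminus p\Lambda_p:\ Q(z)\equiv c_0\bmod q_0\Z_p\},
\end{align*}
and we put $A_p=0$ elsewhere. We must check that this gives a vector of the Kirillov model. That is clear if $K_p$ is a field, since $0\notin E$. If $K_p=\Q_p\times\Q_p$, we cut $E$ into finitely many compact open boxes $E_1\times E_2$, on each of which one coordinate, say $z_1$, has constant non-zero absolute value. On such a box $|\Nm z|_p^{1/2}A_p(z)$ is a constant multiple of
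\begin{align*}
\mathbf 1_{E_1}(z_1)\cdot\mathbf 1_{E_2}(z_2)W_p(tz_2),
\end{align*}
where $t\in\Q_p^\times$ and $W_p$ is the newvector of $\pi_p$. The Kirillov model is stable under dilation, and also under multiplication by $\mathbf 1_{E_2}$, which is constant near $0$. This proves the claim.

Put $A(z)=\prod_pA_p(z)$ and $A(0)=0$. Then (1) follows from \eqref{Ap}. Property (2) is the Fourier-Whittaker expansion together with the product formula. Property (3) holds for every smooth cusp form; see \cite{Cog}.
\end{proof}

We write $G(z)=A(z)W(z/Y)$. Since $\phi$ is bounded, Parseval's identity gives
\begin{align}\label{RS}
\sum_{z\in\Lambda}|G(z)|^2\ll X.
\end{align}

\subsection{The Voronoi formula}

Let $\MM$ be the dual lattice of $N_0\OO$. Let $\LL$ be a fixed integer multiple of the dual lattice of $\Lambda$ such that $\LL\subset N_0\OO$. Consider an integer $q$ which is a product of distinct large primes, all inert in $K$. Let $\mathcal A_q$ be the set of $a\in\LL/q\LL$ with $a\notin p\LL$ for every prime $p\mid q$. We have $\LL/q\LL\cong\OO/q\OO$, and $\mathcal A_q$ corresponds to the invertible classes. For $a\in\mathcal A_q$ we choose
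\begin{align*}
a^*\in N_0\OO\quad\text{with}\quad aa^*\equiv1\bmod q\OO.
\end{align*}
It is unique modulo $qN_0\OO$. For $\eta\in K_\infty$ put
\begin{align}\label{F}
F_\eta(\xi)=\phi\big(n(\xi)d(1/Y)n(\eta)\big)=\frac1Y\sum_{z\in\Lambda}G(z)e(\langle z,\xi+\eta/Y\rangle).
\end{align}
This function is bounded uniformly in $\xi$ and $\eta$.

\begin{lemma}\label{voronoi}
Let $|\eta|\leq R$. There are smooth functions $b_\eta(m;t)$ of $t\in[C,4C]$ such that, for every $q\in[C,4C]$ as above with $q\equiv1\bmod N_0$ and every $a\in\mathcal A_q$,
\begin{align*}
F_\eta\Big(\frac aq\Big)=\sum_{0\neq m\in\MM}b_\eta(m;q)\,e\Big(\frac{\langle m,a^*\rangle}{q}\Big).
\end{align*}
They satisfy, for every $j\geq0$,
\begin{align}\label{bbounds}
\sum_m|b_\eta(m;t)|^2\ll1,\quad \sum_m\Big|\frac{\partial}{\partial t}b_\eta(m;t)\Big|^2\ll\frac{R^2}{C^2},\quad b_\eta(m;t)\ll_j\Big(\frac{R^2C^2}{Y|m|}\Big)^j.
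\end{align}
\end{lemma}

\begin{proof}
Put $\alpha=(1-aa^*)/q\in\OO$. In the identity
\begin{align*}
\begin{pmatrix}q&-a\\a^*&\alpha\end{pmatrix}n(a/q)=\bar n(a^*/q)\,d(q^2),
\end{align*}
the first matrix lies in $\Gamma(N_0)$. Hence $F_\eta(a/q)=\Psi(a^*/q,q)$, where
\begin{align*}
\Psi(r,t)=\phi\big(\bar n(r)d(t^2/Y)n(\eta)\big).
\end{align*}
As a function of $r$, this is $N_0\OO$-periodic with mean zero. We let $b_\eta(m;t)$ be its Fourier coefficients. We have $\bar n(r)d(y)=d(y)\bar n(yr)$, and $\mathrm{Ad}(n(-\eta))$ enlarges a lower nilpotent element by a factor $O(R^2)$ and a diagonal element by a factor $O(R)$. Therefore the derivatives of $\Psi$ of order $j$ in $r$ are $O_j((R^2C^2/Y)^j)$, and $t\,\partial\Psi/\partial t\ll R$. Now \eqref{bbounds} follows from Parseval's identity and integration by parts.
\end{proof}

\subsection{A delta method on the lattice $\Lambda$}

Fix a reduced class $b\bmod 4|D|N_0$ with Kronecker symbol $(4D/b)=-1$. Let $\mathcal P$ be the set of primes $p\in[P,2P]$ in the class $b$, and let $\mathcal L$ be the set of primes $\ell\in[L,2L]$ in the inverse class. These two sets are disjoint and consist of inert primes. We have
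\begin{align*}
|\mathcal P|\gg P/\log P,\qquad |\mathcal L|\gg L/\log L,\qquad p\ell\equiv1\bmod N_0.
\end{align*}
For $u\in\Lambda$ put
\begin{align*}
\Delta(u)=\E_{p\in\mathcal P}\ \E_{\ell\in\mathcal L}\ \E_{a\in\mathcal A_{p\ell}}e\Big(\frac{\langle u,a\rangle}{p\ell}\Big).
\end{align*}

\begin{lemma}\label{delta}
We have $\Delta(0)=1$. For $1\leq U\leq Y^2$ we have
\begin{align*}
\sum_{0<|u|\leq U}|\Delta(u)|^2\ll Y^\epsilon U^2C^{-3}.
\end{align*}
\end{lemma}

\begin{proof}
By the Chinese remainder theorem, $\Delta(u)=\E_pr_p(u)\cdot\E_\ell r_\ell(u)$, where $r_p(u)=1$ if $u\in p\Lambda$ and $r_p(u)=-1/(p^2-1)$ otherwise. A non-zero $u$ with $|u|\leq Y^2$ is divisible by only $O(1)$ of our primes. Hence
\begin{align*}
|\Delta(u)|^2\ll\Big(\frac1{P^4}+\frac1{|\mathcal P|^2}\sum_{p\in\mathcal P}\mathbf 1_{p\Lambda}(u)\Big)\Big(\frac1{L^4}+\frac1{|\mathcal L|^2}\sum_{\ell\in\mathcal L}\mathbf 1_{\ell\Lambda}(u)\Big).
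\end{align*}
For every integer $k\geq1$ there are $O(U^2/k^2)$ non-zero $u\in k\Lambda$ with $|u|\leq U$. So the sum over $u$ is $O(Y^\epsilon U^2P^{-3}L^{-3})$.
\end{proof}

\section{The set-up and outline of proof}

Let $V$ be a smooth function supported in $[1/2,3]$ with $V^{(j)}\ll_jH^j$ for $j\geq0$. Then $w(y)=\Theta(y)V(Q(y))$ is supported in $\Omega$, and its derivatives of order $j$ are $O_j(H^j)$. Put
\begin{align*}
S(h)=S_Q(h)=\sum_{z\ \mathrm{primitive}}G(z)w(z/Y)e(hx(z)).
\end{align*}

\begin{lemma}\label{smooth}
For any interval $I\subset[X,2X]$ there is a function $V$ as above such that, for all $h$,
\begin{align*}
\sum_{c\in I}\varpi(c)\lambda_f(c)\rho_h(c)=\sum_QS_Q(h)+O(XH^{-1/2}).
\end{align*}
\end{lemma}

\begin{proof}
Take $0\leq V\leq1$ equal to $1$ on $X^{-1}I$ and supported within $1/H$ of this interval. By Lemmas \ref{roots} and \ref{phi}, the error is at most the sum of $|G(z)|$ over those $z\in Y\Omega$ for which $Q(z)$ is within $X/H$ of an endpoint of $I$. There are $O(X/H+Y)=O(X/H)$ such $z$. Now apply Cauchy's inequality and \eqref{RS}.
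\end{proof}

The trivial bound for $S(h)$ is $O(X)$. We will save a factor $H^{1/2}$ by means of a mean square estimate.

\begin{proposition}\label{meansq}
For any integer $h$ with $|h|\leq X$, we have
\begin{align*}
\sum_{|j-h|\leq X/H}|S(j)|^2\ll\frac{X^2}{H}.
\end{align*}
\end{proposition}

\subsection{Neighbouring roots}

For $y\in\R^2$ with $Q(y)\neq0$, let $s(y)$ be the unique matrix in $\SL(2,\R)$ whose bottom row is $y$ and whose top row is $B$-orthogonal to $y$. If $\gamma\in\SL(2,\Z)$ and $Q(y\gamma)\neq0$, then $s(y)\gamma$ and $s(y\gamma)$ have the same bottom row. We may therefore define a real number $\tau(y,\gamma)$ by
\begin{align}\label{tau}
s(y)\gamma=n(\tau(y,\gamma))\,s(y\gamma).
\end{align}
For $t>0$ we have $s(ty)=d(t^{-2})s(y)$, and so
\begin{align}\label{homog}
\tau(ty,\gamma)=t^{-2}\tau(y,\gamma).
\end{align}

Fix an even smooth function $k\geq0$, supported in $[-1/8,1/8]$, such that $\hat k\geq0$ and $\hat k(0)=1$. Then $\hat k\geq1/2$ on $[-1,1]$. Put $G_w(z)=G(z)w(z/Y)$ and
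\begin{align*}
\mathcal T=\sum_{\gamma\in\SL(2,\Z)}\ \sum_{z\in\Lambda}G_w(z)\overline{G_w(z\gamma)}\;k\Big(\frac{X\tau(z,\gamma)}{H}\Big)e(-h\tau(z,\gamma)).
\end{align*}
Here $z$ is not required to be primitive. The next lemma shows that the imprimitive vectors can be admitted by positivity.

\begin{lemma}\label{vdc}
We have
\begin{align*}
\sum_{|j-h|\leq X/H}|S(j)|^2\leq\frac{2X}{H}\,\mathcal T.
\end{align*}
\end{lemma}

\begin{proof}
Let $z_0$ and $z_1$ be primitive. A matrix $\gamma_0\in\SL(2,\Z)$ with bottom row $z_0$ equals $n(x)s(z_0)$ with $x\equiv x(z_0)\bmod1$. By \eqref{tau},
\begin{align*}
\gamma_0\gamma=n\big(x+\tau(z_0,\gamma)\big)s(z_0\gamma).
\end{align*}
As $\gamma$ runs over the solutions of $z_0\gamma=z_1$, the product $\gamma_0\gamma$ runs over all matrices in $\SL(2,\Z)$ with bottom row $z_1$. Hence $\tau(z_0,\gamma)$ takes each value in $x(z_1)-x(z_0)+\Z$ exactly once.

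In $\mathcal T$ write $z=gz_0$, with $g\geq1$ and $z_0$ primitive, and put $z_1=z_0\gamma$. Use \eqref{homog} and apply Poisson summation to the sum over $\gamma$ with $z_0$ and $z_1$ fixed. This gives
\begin{align*}
\mathcal T=\frac HX\sum_{g\geq1}g^2\sum_{j\in\Z}\hat k\Big(\frac{H(h-g^2j)}{X}\Big)\bigg|\sum_{z_0\ \mathrm{primitive}}G_w(gz_0)e(jx(z_0))\bigg|^2.
\end{align*}
Every term is non-negative. We keep those with $g=1$ and $|j-h|\leq X/H$.
\end{proof}

The individual terms of $\mathcal T$ will be estimated by the next result, whose proof occupies the rest of this section and Sections \ref{secvor}--\ref{seccauchy}.

\begin{proposition}\label{corr}
Let $\gamma\in\SL(2,\Z)$ satisfy $\|\gamma\|\leq R$, and suppose that the form $Q(z\gamma)$ is not a constant multiple of $Q(z)$. Let $|\eta|,|\eta'|\leq R$. Then
\begin{align*}
\mathcal C:=\sum_{z\in\Lambda}G(z)\overline{G(z\gamma)}\,e\Big(\frac{\langle z,\eta\rangle-\langle z\gamma,\eta'\rangle}{Y}\Big)\ll Y^{2-\frac1{60}+\epsilon}.
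\end{align*}
\end{proposition}

\subsection{An application of the delta method}

Let $M$ be the adjoint of $z\mapsto z\gamma$, so that $\langle z\gamma,\xi\rangle=\langle z,M\xi\rangle$. It is an automorphism of $\LL$ of norm $O(R)$, and it permutes each set $\mathcal A_q$. By \eqref{F},
\begin{align*}
J(\xi):=F_\eta(M\xi)\overline{F_{\eta'}(\xi)}=\sum_{u\in\Lambda}\hat J(u)e(\langle u,\xi\rangle)
\end{align*}
is a trigonometric polynomial whose frequencies $u=z\gamma-z'$ have size $O(RY)$. Its constant term is $\hat J(0)=Y^{-2}\mathcal C$. As $J$ is bounded, we have $\sum_u|\hat J(u)|^2\ll1$. Now
\begin{align*}
\E_{p}\,\E_{\ell}\,\E_{a\in\mathcal A_{p\ell}}J\Big(\frac a{p\ell}\Big)=\sum_u\hat J(u)\Delta(u).
\end{align*}
By Cauchy's inequality and Lemma \ref{delta}, the terms $u\neq0$ contribute $O(Y^{1+\epsilon}RC^{-3/2})$. In view of \eqref{param}, we obtain
\begin{align}\label{afterdelta}
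Y^{-2}\mathcal C=\E_{p\in\mathcal P}\mathcal D(p)+O\big(Y^{-\frac1{60}+\epsilon}\big),\qquad \mathcal D(p)=\E_{\ell\in\mathcal L}\ \E_{a\in\mathcal A_{p\ell}}J\Big(\frac a{p\ell}\Big).
\end{align}

\subsection{Sketch of proof}

This subsection is informal and is not used later. Ignore the powers of $R$. The delta method in two dimensions requires moduli $q$ just above $Y^{2/3}$. After the Voronoi formula each dual variable has size $q^2/Y\approx q^{1/2}$, so each dual sum has about $q$ terms, with coefficients of $\ell^2$-norm one. The average over $a$ is a character sum of size $1/q$. Estimating trivially at this point gives
\begin{align*}
\mathcal D(p)\ll q^{1/2}\cdot q^{1/2}\cdot q^{-1}=1,
\end{align*}
which is exactly the trivial bound for $\mathcal C$. Any further power saving will therefore do. The character sum modulo $p\ell$ is a product of a sum modulo $p$ and a sum modulo $\ell$, and neither factor depends on the other modulus. Since $L^2$ is smaller than the size of the dual variables, the factors for different $\ell$ are orthogonal. This saves $L^{1/2}$.

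\section{Applications of the Voronoi formula}\label{secvor}

For $q\in\{p,\ell,p\ell\}$ and $m,m'\in\MM$, define
\begin{align}\label{charsum}
\CC(m,m';q)=\E_{a\in\mathcal A_q}e\Big(\frac{\langle m,(Ma)^*\rangle-\langle m',a^*\rangle}{q}\Big),
\end{align}
where the inverses are taken modulo $q$. Put
\begin{align*}
Z=Y^{\epsilon}R^2C^2/Y=Y^{\frac{13}{36}+\frac1{120}+\epsilon}.
\end{align*}
For small $\epsilon$, it follows from \eqref{param} that
\begin{align}\label{sizes}
L^2=o(Z)\qquad\text{and}\qquad R^2Z=o(P).
\end{align}

\begin{lemma}\label{dual}
Up to a negligible error, we have
\begin{align*}
\mathcal D(p)=\sum_{0<|m|,|m'|\leq Z}\ \E_{\ell\in\mathcal L}\beta(m,m';p\ell)\,\CC(m,m';p\ell),
\end{align*}
where, for $t\in[C,4C]$,
\begin{align}\label{beta}
\sum_{m,m'}|\beta(m,m';t)|^2\ll1,\qquad\sum_{m,m'}\Big|\frac{\partial}{\partial t}\beta(m,m';t)\Big|^2\ll\frac{R^2}{C^2}.
\end{align}
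\end{lemma}

\begin{proof}
Apply Lemma \ref{voronoi} to $F_\eta(Ma/p\ell)$ and to $F_{\eta'}(a/p\ell)$, and put
\begin{align*}
\beta(m,m';t)=b_\eta(m;t)\overline{b_{\eta'}(m';t)}.
\end{align*}
The first two bounds in \eqref{bbounds} give \eqref{beta}. The third, together with $|\CC|\leq1$, shows that the terms with $\max(|m|,|m'|)>Z$ are negligible.
\end{proof}

\section{Analysis of the character sum}\label{secchar}

This is the only place where the hypothesis on $Q(z\gamma)$ enters.

\begin{lemma}\label{char}
Let $p\in\mathcal P$, $\ell\in\mathcal L$ and $0<|m|,|m'|\leq Z$. Then
\begin{align*}
\CC(m,m';p\ell)=\CC(m,m';p)\,\CC(m,m';\ell)\qquad\text{and}\qquad\CC(m,m';p)\ll\frac1p.
\end{align*}
\end{lemma}

\begin{proof}
Multiplying $aa^*\equiv1\bmod q\OO$ by $a^\sigma\in N_0\OO$, we get $\Nm(a)a^*\equiv a^\sigma\bmod qN_0\OO$. So the numerator in \eqref{charsum} is congruent modulo $q$ to
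\begin{align}\label{phase}
\frac{\Phi(a)}{\Nm(a)\Nm(Ma)},\qquad\Phi(a)=\langle m,(Ma)^\sigma\rangle\,\Nm(a)-\langle m',a^\sigma\rangle\,\Nm(Ma).
\end{align}
In a fixed basis of $\LL$, the polynomial $\Phi$ is an integral binary cubic form with coefficients $O(R^2Z)$. The rational function in \eqref{phase} is homogeneous of degree $-1$.

By the Chinese remainder theorem, the average modulo $p\ell$ is the product of an average modulo $p$, with the phase multiplied by $\bar\ell$, and an average modulo $\ell$, with the phase multiplied by $\bar p$. By homogeneity, the substitutions $a\mapsto\bar\ell a$ and $a\mapsto\bar pa$ remove these two multipliers. This proves the first assertion.

Next we show that $\Phi$ is not the zero form. Suppose that it is. The quadratic forms $\Nm(a)$ and $\Nm(Ma)$ are irreducible over $\Q$, and the linear forms in \eqref{phase} are non-zero. By unique factorisation, $\Nm(Ma)$ is a constant multiple of $\Nm(a)$. Put $t=M(1)\in K^\times$. Then $t^{-1}M$ is an isometry of $\Nm$ which fixes $1$, so it is the identity or $\sigma$. Taking adjoints, we find that $z\gamma$ is either $tz$ for all $z$, or $(tz)^\sigma$ for all $z$. Thus $Q(z\gamma)=\Nm(t)Q(z)$, contrary to the hypothesis.

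By \eqref{sizes}, the coefficients of $\Phi$ are smaller than $p$ in absolute value, so $\Phi$ is also non-zero modulo $p$. It therefore vanishes on at most three of the $p+1$ lines through the origin in $\LL/p\LL$. The non-zero points of such a line contribute $p-1$ to the exponential sum. By homogeneity, those of any other line contribute $-1$. Hence
\begin{align*}
|\CC(m,m';p)|\leq\frac{3(p-1)+p+1}{p^2-1}\ll\frac1p.
\end{align*}
This is the second assertion.
\end{proof}

\section{Cauchy and Poisson}\label{seccauchy}

\subsection{Cauchy's inequality}

Fix $p\in\mathcal P$. For $t\in[C,4C]$ put
\begin{align*}
\Sigma(m,m';t)=\frac1{|\mathcal L|}\sum_{\substack{\ell\in\mathcal L\\ p\ell\geq t}}\CC(m,m';\ell),\qquad\Xi(t)=\sum_{|m|,|m'|\leq Z}|\Sigma(m,m';t)|^2.
\end{align*}
By Lemmas \ref{dual} and \ref{char} and partial summation, $\mathcal D(p)$ differs by a negligible amount from
\begin{align*}
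\sum_{0<|m|,|m'|\leq Z}\CC(m,m';p)\Big(\beta(m,m';C)\Sigma(m,m';C)+\int_C^{4C}\frac{\partial\beta}{\partial t}(m,m';t)\Sigma(m,m';t)\,\mathrm dt\Big).
\end{align*}
We bound $\CC(m,m';p)$ by Lemma \ref{char} and apply Cauchy's inequality in $(m,m')$. By \eqref{beta}, apart from a negligible term,
\begin{align}\label{aftercauchy}
\mathcal D(p)\ll\frac RP\,\max_t\Xi(t)^{1/2}.
\end{align}

\subsection{Poisson summation}

Only the diagonal survives in $\Xi(t)$.

\begin{lemma}\label{poisson}
We have $\Xi(t)\ll Y^\epsilon Z^4L^{-3}$.
\end{lemma}

\begin{proof}
Let $\psi\geq0$ be a fixed Schwartz function on $K_\infty$ which is at least $1$ on the unit ball and has compactly supported Fourier transform. For fixed $m$ we have
\begin{align*}
\Sigma(m,m';t)=\sum_{\ell\in\mathcal L}\ \sum_{a\in\mathcal A_\ell}v(\ell,a)\,e\Big(-\Big\langle m',\frac{a^*}{\ell}\Big\rangle\Big),\qquad|v(\ell,a)|\leq\frac1{|\mathcal L|(\ell^2-1)},
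\end{align*}
where $v(\ell,a)$ does not depend on $m'$. We insert the weight $\psi(m'/Z)$, open the square and apply Poisson summation over $m'\in\MM$. A pair $(\ell_1,a_1)$, $(\ell_2,a_2)$ contributes only if
\begin{align*}
\theta=\frac{a_1^*}{\ell_1}-\frac{a_2^*}{\ell_2}
\end{align*}
lies within $O(1/Z)$ of $N_0\OO$. Since $\ell_1\ell_2\theta\in N_0\OO$ and $L^2=o(Z)$, this forces $\theta\in N_0\OO$. As $a_1^*$ is invertible modulo $\ell_1$, it follows that $\ell_1=\ell_2$, and then that $a_1=a_2$. Consequently
\begin{align*}
\sum_{|m'|\leq Z}|\Sigma(m,m';t)|^2\ll Z^2\sum_{\ell,a}|v(\ell,a)|^2\ll\frac{Z^2}{|\mathcal L|L^2}.
\end{align*}
It remains to sum over the $O(Z^2)$ values of $m$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{corr}]
By \eqref{aftercauchy}, Lemma \ref{poisson} and \eqref{param},
\begin{align*}
\mathcal D(p)\ll Y^\epsilon\frac{RZ^2}{CL^{1/2}}\ll Y^\epsilon\frac{R^5C^3}{Y^2L^{1/2}}=Y^{\frac1{48}+\frac1{24}-\frac1{12}+\epsilon}=Y^{-\frac1{48}+\epsilon}.
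\end{align*}
This is smaller than the error term in \eqref{afterdelta}, so $\mathcal C\ll Y^{2-1/60+\epsilon}$.
\end{proof}

\section{Conclusion: Proofs of Theorems \ref{Main} and \ref{Salie}}

\begin{proof}[\bf Proof of Proposition \ref{meansq}]
By Lemma \ref{vdc}, it suffices to show that $\mathcal T\ll X$. For $y,y'\in\{Q>0\}$, let $\tau_\gamma(y,y')$ be the upper right entry of $s(y)\gamma s(y')^{-1}$. By \eqref{tau} and \eqref{homog}, we have $X\tau(z,\gamma)=\tau_\gamma(z/Y,z\gamma/Y)$. Thus
\begin{align*}
\mathcal T=\sum_\gamma\sum_{z\in\Lambda}G(z)\overline{G(z\gamma)}\,w_\gamma\Big(\frac zY,\frac{z\gamma}Y\Big),
\end{align*}
where
\begin{align*}
w_\gamma(y,y')=w(y)\overline{w(y')}\,k\Big(\frac{\tau_\gamma(y,y')}{H}\Big)e\Big(-\frac hX\tau_\gamma(y,y')\Big).
\end{align*}
If $\gamma$ contributes, then \eqref{tau} gives
\begin{align}\label{gammasize}
\gamma=s(y)^{-1}n(t)s(y')\quad\text{with}\quad y,y'\in\Omega,\quad|t|\leq H.
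\end{align}
Hence $\|\gamma\|\ll H$, and in particular $\|\gamma\|\leq R$. There are $O(H^2)$ such matrices.

Suppose first that $Q(z\gamma)$ is a constant multiple of $Q(z)$. Then $\gamma$ preserves $B$-orthogonality, so $s(y)\gamma=s(y\gamma)$ and $t=0$ in \eqref{gammasize}. Only $O(1)$ such matrices occur. Each contributes $O(X)$, by Cauchy's inequality and \eqref{RS}.

For the other $\gamma$ we separate the variables by Fourier inversion:
\begin{align*}
w_\gamma(y,y')=\iint_{K_\infty\times K_\infty}\hat w_\gamma(\eta,\eta')\,e(\langle y,\eta\rangle-\langle y',\eta'\rangle)\,\mathrm d\eta\,\mathrm d\eta'.
\end{align*}
On $\Omega\times\Omega$, every derivative of $\tau_\gamma$ is $O(H)$. As $|h|\leq X$, the derivatives of $w_\gamma$ of order $j$ are $O_j(H^j)$. Since $R/H$ is a positive power of $Y$, the range $\max(|\eta|,|\eta'|)>R$ makes a negligible contribution. The remaining range has volume $O(R^4)$, so by Cauchy's inequality and Plancherel's theorem the integral of $|\hat w_\gamma|$ over it is $O(R^2)$. Applying Proposition \ref{corr}, we arrive at
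\begin{align*}
\mathcal T\ll X+H^2R^2Y^{2-\frac1{60}+\epsilon}=X+XY^{-\frac1{3000}+\epsilon}.
\end{align*}
For small $\epsilon$ the right side is $O(X)$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{Main}]
Keeping only the term $j=h$ in Proposition \ref{meansq}, we get $S(h)\ll XH^{-1/2}$. Since $H=X^{1/500}$, Lemma \ref{smooth} gives the required bound.
\end{proof}

By Lemma \ref{roots} and \eqref{RS}, a dyadic block $X'<c\leq2X'$ always contributes $O(X')$, whatever the value of $h$. Using this for $X'<X^{999/1000}$ and Theorem \ref{Main} for larger $X'$, we obtain
\begin{align}\label{full}
\sum_{c\leq X}\varpi(c)\lambda_f(c)\rho_h(c)\ll X^{1-\frac1{1000}}\qquad\big(|h|\leq X^{999/1000}\big).
\end{align}

\begin{proof}[\bf Proof of Theorem \ref{Salie}]
Let $\varepsilon_c$ be $1$ or $i$ according as $c\equiv1$ or $3\bmod4$. For $(c,2n)=1$, Sali\'e's formula \cite[Lemma 12.4]{IK} reads
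\begin{align*}
\frac{T(m,n;c)}{\sqrt c}=\varepsilon_c\Big(\frac nc\Big)\sum_{\nu^2\equiv mn\bmod c}e\Big(\frac{2\nu}c\Big).
\end{align*}
The factor $\varepsilon_c(\frac nc)$, extended by zero when $(c,2n)>1$, has period $4|n|$. We take it as $\varpi$ and apply \eqref{full} with $D=mn$ and $h=2$.
\end{proof}

\end{document}
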